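\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in,8in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{rmk}[subsubsection]{Remark}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{constr}[subsubsection]{Construction}
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\MIC}{MIC}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\spmap}{sp}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
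\newcommand{\VV}{\mathbf{V}}
\newcommand{\Kb}{{\overline{K}}}
\newcommand{\Xb}{{\overline{X}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\lb}{\mathrm{lb}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}

\title[A Riemann--Hilbert correspondence for rigid analytic spaces]
{A Riemann--Hilbert correspondence for rigid analytic spaces \\ through Huber's compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a Riemann--Hilbert correspondence for smooth, quasi-compact, separated rigid analytic spaces over $K=\CC((t))$, assuming neither algebraicity, nor properness, nor good reduction. Over the field of Puiseux series, the integrable connections that are regular at every point of Huber's universal compactification are equivalent to the locally bounded local systems on the Betti realization. The equivalence identifies de Rham cohomology with singular cohomology. We also show that smooth proper direct images preserve regularity.
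\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Del} Deligne showed that local systems on a smooth complex variety have an algebraic description: they are the integrable connections satisfying a regularity condition at infinity. His result is the model for this article, so we begin by stating it.

\begin{thm}[{\cite[II.5.9, II.6.2]{Del}}]\label{thm:deligne}
Let $U$ be a smooth complex variety. Passing to analytic horizontal sections is an equivalence between regular integrable connections on $U$ and complex local systems on $U(\CC)$. It identifies algebraic de Rham cohomology with singular cohomology.
\end{thm}

Let $X$ be a smooth, quasi-compact, separated rigid space over $K=\CC((t))$. Both ``infinity'' and ``$U(\CC)$'' have counterparts for $X$. The first is Huber's universal compactification $\Xb$ \cite{Hub}. Kobak \cite{Kob} described it in terms of formal models, with applications involving semistable models in mind, and Achinger, H\"ubner, Lara and Stix \cite{AHLS} used it to study tame covers. The second is the Betti realization $\Psi$ of Achinger and Talpo \cite{AT}. After a finite extension of $K$, the space $X$ has a strictly semistable model, and $\Psi$ is its topological nearby fiber. It is glued along torus bundles from the open parts $Y_j^\circ(\CC)$ of the components of the special fiber. Our aim is to prove the counterpart of the theorem itself.

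We consider connections that are linear over the ground field, and we allow finite extensions of $K$ inside the field $\Kb$ of Puiseux series. Call a connection \textit{regular} if at every point of $\Xb$ it has a basis in which the connection matrix is an $\Oh^+_{\Xb}$-linear combination of forms $df/f$. Call a local system of $\Kb$-vector spaces on $\Psi$ \textit{locally bounded} if its monodromy on each piece $Y_j^\circ(\CC)$ preserves a lattice.

\begin{thm*}[see Theorems \ref{thm:main} and \ref{thm:gm}]
There is an equivalence of $\Kb$-linear tensor categories
\[
\Sol\colon \bigl\{\text{regular connections on } X_\Kb\bigr\}
\stackrel{\sim}{\longrightarrow}
\bigl\{\text{locally bounded $\Kb$-local systems on } \Psi\bigr\},
\]
and for every regular connection $E$ there is a natural isomorphism
\[
H^*_{\dR}(X_\Kb,E)\simeq H^*(\Psi,\Sol(E)).
\]
Moreover, the Gauss--Manin connections attached to a regular connection and a smooth proper morphism are regular.
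\end{thm*}

For a proper curve, for instance, regular connections correspond to the representations of the surface group that are bounded on each piece of the surface cut along the vanishing cycles. No condition is imposed on how the pieces are glued. In general, the theorem shows that a regular connection has finite-dimensional de Rham cohomology without any overconvergence condition, that its monodromy is Zariski dense in its differential Galois group, and that it is trivial if $X_\Kb$ is simply connected (Corollary \ref{cor:apps}).

Two phenomena prevent us from simply applying a known correspondence modulo powers of $t$. First, a solution does not continue from one component of the special fiber to the next: on the annulus $u_0u_1=t$ one has $u_1^\alpha=t^\alpha u_0^{-\alpha}$, and $t^\alpha$ is not an element of $\Kb$. We assign values in $\Kb$ to $t^\alpha$ and $\log t$, and prove that the resulting sheaf of periods still satisfies the Poincar\'e lemma. Second, a locally bounded local system usually has no global lattice, so it cannot be reduced modulo $t$. The corresponding connection does have a lattice, because monomials in the coordinates absorb the differences between the lattices on adjacent components. This lattice need not be locally free, and algebraizing it is the main step of the proof.

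Our argument depends on Achinger's existence and comparison theorems for regular logarithmic connections \cite{Ach}, which we apply to the components of the special fiber. They are recalled in \S\ref{ss:complex}. The project of a Riemann--Hilbert correspondence on these rigid spaces is also his. We compare our theorem with his announcement, and with the work of Kato--Nakayama and Ogus, in \S\ref{ss:relation-log}. Other related results are discussed in \S\ref{ss:relation-other}.

\subsection{Notation}\label{notation}
We put $K=\CC((t))$, $\Oh_K=\CC[[t]]$ and $\Kb=\bigcup_N\CC((t^{1/N}))$. The letter $L$ denotes a finite extension of $K$ in $\Kb$, the residue of $\alpha\in\Oh_\Kb$ is $\bar\alpha\in\CC$, and $\ii=\sqrt{-1}$. Rigid spaces are regarded as adic spaces. Throughout, $X$ is a smooth, quasi-compact, separated rigid space over $K$ of pure dimension $d$.

All connections are integrable. A \textit{connection on $X_L$} is a coherent sheaf $E$ on $X_L$ with an $L$-linear connection $\nabla\colon E\to E\otimes\Omega^1_{X_L/L}$. Such a sheaf is locally free. We often view it as a connection on $X$ with an action of $L$. The category $\MIC(X_\Kb)$ is the colimit over $L$ of the categories of connections on $X_L$, and $H^*_\dR(X_\Kb,E)=H^*(X_L,E\otimes\Omega^\bullet_{X_L/L})\otimes_L\Kb$. Local systems have finite rank.

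\section{Preliminaries}

This section fixes the geometric setting and states the results that we quote.

\subsection{Points of Huber's compactification}\label{ss:huber}
For $x_0\in X$ let $\kappa(x_0)$ be the residue field of $\Oh^+_{X,x_0}$. We need only the following facts about $\Xb$.

\begin{prop}[{\cite[\S5.1]{Hub}, \cite[\S2.5, \S3.3]{Kob}}]\label{prop:huber}
Every $x\in\Xb$ has a minimal generalization $x_0$ in $X$, and $x$ determines a valuation ring $R_x$ of $\kappa(x_0)$ containing $\CC$. One has $\Oh_{\Xb,x}=\Oh_{X,x_0}$, and $\Oh^+_{\Xb,x}$ is the preimage of $R_x$ in $\Oh^+_{X,x_0}$. For any $x'\in X$, the specializations of $x'$ in $\Xb$ correspond bijectively to the valuation rings of $\kappa(x')$ containing $\CC$.
\end{prop}

For a coherent sheaf $E$ on $X$ we accordingly write $E_x=E_{x_0}$.

\subsection{Semistable models}\label{ss:models}
A \textit{chart} of a formal model $\XX$ of $X$ is an affine open $\Spf A\subset\XX$ with an \'etale map to
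\[
\Spf \Oh_K\langle u_0,\dots,u_r,z_1,\dots,z_{d-r}\rangle/(u_0\cdots u_r-t).
\]
It is \textit{centered} at a closed point $y$ if all $u_i$ and $z_k$ vanish at $y$. The model is \textit{strictly semistable} if it is covered by charts. In that case there is a chart centered at each closed point. By resolution of singularities for formal schemes \cite{Tem} and the semistable reduction theorem \cite{KKMS}, every model of $X$ is dominated by a strictly semistable one after a finite extension of $K$. Such an extension is again a field of Laurent series, and it does not change $\MIC(X_\Kb)$. \emph{From now on we therefore fix a strictly semistable model $\XX$ of $X$ over $\Oh_K$.}

Put $\XX_n=\XX\otimes\Oh_K/t^n$ and $Y=\XX_1$. Let $Y_j$ be the irreducible components of $Y$, with ideals $I_j\subset\Oh_\XX$ and generic points $\eta_j$. Thus $\prod_j I_j=(t)$. The other components cut out a simple normal crossings (snc) divisor $D_j$ on the smooth variety $Y_j$, and we put $Y_j^\circ=Y_j\setminus D_j$. A \textit{stratum} is a connected component of the set of points that lie on a given collection of the $Y_j$ and on no others. There are finitely many strata. We regard sheaves on $X$ as sheaves on $\XX$ by direct image along the specialization map $\spmap\colon X\to\XX$.

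Let $\Omega$ be the sheaf of continuous logarithmic differentials of $\XX$ over $\Oh_K$. On a chart it has the basis $\dlog u_1,\dots,\dlog u_r,dz_1,\dots,dz_{d-r}$. The dual basis consists of the commuting derivations
\[
\theta_i=u_i\frac{\partial}{\partial u_i}-u_0\frac{\partial}{\partial u_0}\quad(1\le i\le r),
\qquad \partial_k=\frac{\partial}{\partial z_k}.
\]
We put $\theta_0=0$, and use the same symbols for the action of these derivations through a connection. We have $\Omega[1/t]=\Omega^1_{X/K}$ and $\Omega|_{Y_j}=\Omega^1_{Y_j}(\log D_j)$.

The monomial $u_0^{a_0}\cdots u_r^{a_r}$ is an eigenvector of $(\theta_1,\dots,\theta_r)$ of \textit{weight} $(a_i-a_0)_i\in\ZZ^r$. For each $m\in\ZZ^r$ exactly one monomial of weight $m$ is not divisible by $t$. We denote it by $u^{[m]}$.

\subsection{Analytification and the Betti realization}\label{ss:betti}
Let $S=Y(\CC)$ with the classical topology, and let $S^\circ=\bigsqcup_jY_j^\circ(\CC)$. For a coherent sheaf $\cE$ on $\XX$ without $t$-torsion, define a sheaf on $S$ by
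\[
\cE^h=\varprojlim_n\,(\cE/t^n)^\an .
\]
Cartan's Theorem B shows that this is also the derived limit and that $\cE^h/t^n=(\cE/t^n)^\an$. We write $\Oh^h=\Oh_\XX^h$. For a vector bundle $E=\cE[1/t]$ on $X$ we put $E^h=\cE^h[1/t]$. This is an additive functor of $E$. Over an affine open of $\XX$ the bundle $E$ is a direct summand of a trivial one, so $E^h=E\otimes_{\Oh_\XX}\Oh^h$.

A chart centered at $y\in S$ identifies a neighborhood $S_\Delta$ of $y$ with $\{u_0\cdots u_r=0\}\subset\Delta$, where $\Delta\subset\CC^{d+1}$ is any small open polydisc around $0$. Put $\Delta_j=\Delta\cap\{u_j=0\}$ and $\Delta_j^\circ=\Delta_j\cap S^\circ$. The ring
\[
R_\Delta=\Oh^h(S_\Delta)=\varprojlim_n\Oh(\Delta)/t^n\ \subset\ \widehat R=\CC[[u,z]]
\]
consists of the series $\sum_{n\ge0}t^nf_n$ in which each $f_n$ converges on $\Delta$ and contains no monomial divisible by $t$. A monomial that is not divisible by $t^n$ is not divisible by some $u_j^n$. Hence, for $f\in\widehat R$,
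\begin{equation}\label{eq:branches}
f\in R_\Delta\iff f \bmod u_j^n \text{ converges on }\Delta\text{ for all } j \text{ and } n.
\end{equation}
On $\Delta_j^\circ$ we have $\Oh^h=\Oh_{\Delta_j^\circ}[[t]]$. The restriction $R_\Delta\to\Oh^h(\Delta_j^\circ)$ is injective, since an element of its kernel is divisible by all powers of $u_j$.

\begin{constr}[Betti realization]
Let $\cM\subset\Oh^h[1/t]^\times$ be the sheaf of groups generated by $(\Oh^h)^\times$ and the local equations of the $Y_j$. A point of $\Psi$ is a point $y\in S$ together with a homomorphism $\arg\colon\cM_y\to S^1$ such that $\arg(t)=1$ and $\arg(g)=g(y)/|g(y)|$ for every unit $g$ of $\Oh^h_y$. The topology is the coarsest one for which the projection $\tau\colon\Psi\to S$ and the locally defined functions $\arg(f)$ are continuous. This space is a fiber of the Betti realization of \cite{AT}, which is a space over the circle.

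In a centered chart, $\tau\inv(S_\Delta)$ is described by polar coordinates $u_i=\rho_i\phi_i$, with $\rho_i\ge0$, $\phi_i\in S^1$, $\prod\rho_i=0$ and $\prod\phi_i=1$. So $\tau$ is proper, and it is an isomorphism over $S^\circ$. We write $\iota\colon S^\circ\to\Psi$ for the resulting dense open embedding. The fiber $T=\tau\inv(y)$ is an $r$-dimensional torus, and the inclusions of $T$ and of each $\Delta_j^\circ$ into $\tau\inv(S_\Delta)$ are homotopy equivalences. Let $\gamma_1,\dots,\gamma_r$ be the basis of $\pi_1(T)$ dual to $\phi_1,\dots,\phi_r$. Finally, $\Psi$ is a locally compact semialgebraic space, so it has the homotopy type of a finite complex.
\end{constr}

\subsection{Regular connections on complex varieties}\label{ss:complex}
We use the following facts from \cite[II.4, II.5]{Del}. A connection on a smooth connected variety $U$ is regular if and only if, for each divisorial valuation of $\CC(U)$, it has at most a logarithmic pole along that valuation in a suitable basis. It suffices to test the boundary divisors of one smooth compactification. In particular regularity depends only on the generic fiber. The condition at any one valuation is stable under subquotients, extensions, tensor products and duals. A regular connection has a \textit{canonical extension} to a logarithmic connection on any snc compactification, and this extension is locally free and functorial. Its meromorphic analytic sections are the sections of moderate growth with respect to a horizontal basis.

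Let $(Z,D)$ be an snc pair over $\CC$ and let $F$ be a coherent sheaf with a logarithmic connection. We do not assume that $F$ is locally free. Local equations of the components of $D$ along a stratum $W$ split the inclusion $\Omega^1_W\subset\Omega_Z^1(\log D)|_W$, and so give a connection on $F|_W$. Achinger calls $F$ \textit{regular} if all these connections are regular. This does not depend on the equations.

\begin{thm}[{Achinger, see \cite[\S1]{Ach}}]\label{thm:achinger}
Let $(Z,D)$ be an snc pair.
\begin{enumerate}[(a)]
\item Analytification is an equivalence from regular logarithmic connections on $(Z,D)$ to coherent analytic sheaves with a logarithmic connection.
\item The algebraic and analytic logarithmic de Rham cohomology of a regular logarithmic connection agree.
\item Let $(\overline Z,\overline D)$ be a proper snc pair containing $Z$ as the complement of a union of components of $\overline D$, with $\overline D\cap Z=D$. A logarithmic connection on $(Z,D)$ is regular if and only if it extends to a coherent logarithmic connection on $(\overline Z,\overline D)$.
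\end{enumerate}
\end{thm}

Part (c) combines (a) with two further results of \cite{Ach}: the existence of canonical extensions, and the regularity of all logarithmic connections on a proper pair.

\section{The Riemann--Hilbert correspondence}

\subsection{Statement of the main theorem}
\begin{definition}\label{def:regular}
For $x\in\Xb$ let $\Omega_x^+\subset\Omega^1_{X/K,x}$ be the $\Oh^+_{\Xb,x}$-submodule generated by the forms $\dlog f=df/f$ with $f\in\Oh_{\Xb,x}^\times$. A connection $E$ on $X$ is \textit{regular at $x$} if $E_x$ has finitely many generators $e_a$ with
\[
\nabla e_a\in\sum_b e_b\otimes\Omega_x^+\quad\text{for all }a.
\]
It is \textit{regular} if it is regular at all $x\in\Xb$. The same definition applies to $X_L$. We write $\MIC^\reg(X_\Kb)\subset\MIC(X_\Kb)$ for the full subcategory of regular connections.
\end{definition}

Regularity is clearly preserved by pullbacks and quotients. One may always take the $e_a$ to be a basis. Indeed, their images in the fiber of $E$ at $x$ generate a free module over the valuation ring at $x$, and some of them form a basis of it. These form a basis of $E_x$, in which the remaining generators have coordinates in $\Oh^+_{\Xb,x}$.

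\begin{definition}
A local system $\VV$ of $\Kb$-vector spaces on $\Psi$ is \textit{locally bounded} if, for every $j$, the monodromy of $\VV|_{Y_j^\circ(\CC)}$ is conjugate to a subgroup of $\mathrm{GL}_n(\Oh_\Kb)$. These local systems form a category $\Loc^\lb(\Psi,\Kb)$.
\end{definition}

Fix once and for all a $\QQ$-linear map $\eps\colon\CC\to\QQ$ with $\eps(1)=1$. For $\alpha\in\Oh_\Kb$ put $\eps(\alpha)=\eps(\bar\alpha)$. This choice enters the definition of the functor $\Sol$ in Construction \ref{const:sol}.

\begin{thm}\label{thm:main}
The functor
\[
\Sol\colon\MIC^\reg(X_\Kb)\longrightarrow\Loc^\lb(\Psi,\Kb)
\]
is an equivalence of $\Kb$-linear tensor categories. For every regular connection $E$ there is a natural isomorphism $H^*_\dR(X_\Kb,E)\simeq H^*(\Psi,\Sol(E))$.
\end{thm}

The proof has four parts. We translate regularity on $\Xb$ into a condition on $\XX$ (Proposition \ref{prop:criterion}) and construct the functor (Proposition \ref{prop:sol}). We then compare cohomology, which gives full faithfulness (Proposition \ref{prop:comparison}). Finally we prove essential surjectivity (Proposition \ref{prop:existence}).

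\subsection{Torsion connections}
A \textit{torsion connection} is a coherent sheaf $F$ on some $\XX_n$ with an $\Oh_K$-linear connection $F\to F\otimes\Omega$. \textit{Analytic torsion connections} are defined in the same way on $\XX_n^\an$. The ideals $I_j$ are stable under the $\theta_i$ and $\partial_k$. Hence $I_jF$ and the subsheaf $F[I_j]$ killed by $I_j$ are subobjects of $F$. A torsion connection killed by $I_j$ is the same thing as a logarithmic connection on $(Y_j,D_j)$.

We call $F$ \textit{regular} if every $F/I_jF$ is regular in the sense of \S\ref{ss:complex}. Equivalently, for each chart, with $I=(u_0,\dots,u_r)$, the operators $\partial_k$ define a regular connection on the sheaf $F/IF$ over the smooth variety $V(I)$.

\begin{lemma}\label{lem:torsion}
\begin{enumerate}[(a)]
\item Regular torsion connections are stable under subobjects, quotients and extensions.
\item A logarithmic connection on $(Y_j,D_j)$ that is torsion-free over $\Oh_{Y_j}$ and has regular generic fiber is regular.
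\item If $F$ is regular, then $R\Gamma(Y,F\otimes\Omega^\bullet)\to R\Gamma(S,(F\otimes\Omega^\bullet)^\an)$ is an isomorphism.
\item If $F$ is regular, then every coherent subsheaf $\cH\subset F^\an$ stable under the connection is the analytification of a subobject of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{(a)} Quotients and extensions are handled by the right exactness of $F\mapsto F/IF$. The $\partial_k$ commute with the $u_i$, so $I^aF/I^{a+1}F$ is a quotient of a sum of copies of $F/IF$ as a connection on $V(I)$. If $F'\subset F$, then $F'\cap I^aF\subset IF'$ for large $a$ by the Artin--Rees lemma. So $F'/IF'$ is an iterated extension of subquotients of regular connections.

\textit{(b)} Such a sheaf embeds in $G(kD_j)$ for large $k$, where $G$ is the canonical extension of its restriction to $Y_j^\circ$. By Theorem \ref{thm:achinger}(c) the latter sheaf is regular. Now apply (a).

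\textit{(c)} Since $\prod I_j=(t)$, the sheaf $F$ has a finite filtration in which each graded piece is killed by some $I_j$. The pieces are regular by (a), and Theorem \ref{thm:achinger}(b) applies to them.

\textit{(d)} We use induction on the number $k$ of factors in a product $I_{j_1}\cdots I_{j_k}$ that kills $\cH$. The case $k=0$ is trivial. The sheaf $\cH[I_{j_1}]$ is a subobject of $F[I_{j_1}]^\an$. By (a) and Theorem \ref{thm:achinger}(a), it equals $(F')^\an$ for a subobject $F'\subset F$. The quotient $\cH/(F')^\an\subset(F/F')^\an$ is killed by $I_{j_2}\cdots I_{j_k}$, so it is algebraic. Hence so is its preimage $\cH$.
\end{proof}

\begin{lemma}\label{lem:constructible}
Let $F$ be an analytic torsion connection. Its support is a union of strata, and the cohomology sheaves of $F\otimes\Omega^\bullet$ are locally constant along each stratum.
\end{lemma}
\begin{proof}
Work in a centered chart and let $p(u,z)=u$. The $\partial_k$ define a connection on $F$ relative to the smooth map $p$ from $\XX_n^\an$ to $\{t^n=0\}\subset\CC^{r+1}$. By \cite[I.2.23]{Del}, near the center we have $F=p^*F_0$ for a coherent sheaf $F_0$, and the relative de Rham complex resolves $p\inv F_0$. So $F\otimes\Omega^\bullet$ is quasi-isomorphic to the Koszul complex of the $\theta_i$ on $p\inv F_0$. Along the stratum $\{u=0\}$ this is a complex of constant sheaves, and the vanishing of the stalks of $F$ is a locally constant condition.
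\end{proof}

\subsection{Regularity through formal models}
Let $E$ be a connection on $X_L$. A \textit{lattice} of $E$ is a coherent $\Oh_\XX\otimes_{\Oh_K}\Oh_L$-submodule $\cE\subset E$ with $\cE[1/t]=E$ and $\nabla\cE\subset\cE\otimes\Omega$.

The ring $\Oh_j=\Oh_{\XX,\eta_j}\otimes_{\Oh_K}\Oh_L$ is a discrete valuation ring with residue field $\CC(Y_j)$. A uniformizer $\varpi$ of $L$ is also a uniformizer of $\Oh_j$. A \textit{lattice at $\eta_j$} is an $\Oh_j$-lattice $M_j\subset E_{\eta_j}$ with $\nabla M_j\subset M_j\otimes\Omega_{\eta_j}$. Its \textit{reduction} $M_j/\varpi$ is a connection over $\CC(Y_j)$. The Jordan--H\"older factors of the reduction do not depend on $M_j$. As usual, one reduces to two lattices with $\varpi M_j\subset M_j'\subset M_j$. Both reductions are then extensions of $M_j/M_j'$ and $M_j'/\varpi M_j$, in opposite orders.

\begin{constr}[Saturated lattices]\label{const:saturated}
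Given a lattice $M_j$ at each $\eta_j$, let $\cE\subset E$ be the sheaf of sections whose germ at each $\eta_j$ lies in $M_j$. It is stable under $\nabla$ and $\Oh_L$. We check that it is coherent.

Choose a coherent $\cE_0\subset E$ with $\cE_0[1/t]=E$. Since $Y$ is reduced, a section of $\Oh_\XX[1/t]$ that is integral at the $\eta_j$ lies in $\Oh_\XX$. Since $E$ is locally on $\XX$ a direct summand of a trivial bundle, it follows that $t^c\cE_0\subset\cE\subset t^{-c}\cE_0$ for some $c$. Now $\cE/t^c\cE_0$ is the kernel of the map of quasi-coherent sheaves
\[
t^{-c}\cE_0/t^c\cE_0\longrightarrow\bigoplus_j(\eta_j)_*\bigl(t^{-c}\cE_{0,\eta_j}/M_j\bigr)
\]
on the noetherian scheme $\XX_{2c}$. So $\cE$ is a lattice. We call it the \textit{saturated lattice} of $(M_j)$.

By definition $\cE/t$ embeds in $\bigoplus_jF_j$, where $F_j$ is its image in $(\eta_j)_*(M_j/t)$. Each $F_j$ is a torsion-free logarithmic connection on $(Y_j,D_j)$. In particular, a local section of $(\cE/t)^\an$ that vanishes on $S^\circ$ is zero. By induction on the power of $t$ in the denominator, we conclude that
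\begin{equation}\label{eq:saturated}
\text{a local section of $E^h$ lies in $\cE^h$ if its restriction to $S^\circ$ does.}
\end{equation}
\end{constr}

\begin{prop}\label{prop:criterion}
For a connection $E$ on $X_L$ the following are equivalent:
\begin{enumerate}[(a)]
\item $E$ is regular;
\item at each $\eta_j$ there is a lattice with regular reduction;
\item $E$ has a lattice $\cE$ such that the torsion connections $\cE/t^n$ are regular.
\end{enumerate}
If $X$ is proper, these conditions hold as soon as $E$ has a lattice at each $\eta_j$.
\end{prop}
\begin{proof}
\textit{(a)}$\Rightarrow$\textit{(b)}. Admissible blow-ups of $\XX\otimes\Oh_L$ are isomorphisms near $\eta_j$. So there is a unique $\xi\in X_L$ specializing to $\eta_j$, and $\Oh^+_{X_L,\xi}=\Oh_j$. A nonzero element of $\Oh_j[1/t]$ is a power of $\varpi$ times a unit $g$, and its logarithmic derivative is $\dlog g\in\Omega_{\eta_j}\otimes\Oh_L$. Thus regularity at $\xi$ provides a lattice $M_j$.

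Let $v$ be a divisorial valuation of $\CC(Y_j)$, and let $x$ be the corresponding specialization of $\xi$ in $\overline{X_L}$. A basis of $E_x$ as in Definition \ref{def:regular} spans another lattice at $\eta_j$. The connection matrix of its reduction has entries in $\sum_g\Oh_v\dlog g$, where $g$ runs over $\CC(Y_j)^\times$. So this reduction is regular along $v$. The same then holds for $M_j/\varpi$, which has the same Jordan--H\"older factors.

\textit{(b)}$\Rightarrow$\textit{(c)}. Take the saturated lattice. The generic fiber $M_j/t$ of $F_j$ is an iterated extension of copies of $M_j/\varpi$. By Lemma \ref{lem:torsion}(a),(b), first the $F_j$, then $\cE/t$, and then all $\cE/t^n$ are regular.

\textit{(c)}$\Rightarrow$\textit{(a)}. The connection $E$ is a quotient of the pullback to $X_L$ of its underlying connection on $X$. So we may assume that $L=K$. Let $x\in\Xb$, let $x_0$ and $R_x$ be as in Proposition \ref{prop:huber}, and put $y=\spmap(x_0)$. Choose a chart in which $y$ lies on $W=V(I)$, where $I=(u_0,\dots,u_r)$. Then $\cE/I\cE$ is a regular connection on $W$, and the $\theta_i$ are horizontal $\Oh_W$-linear endomorphisms of it. They preserve its canonical extension to an snc compactification $\overline W$.

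Let $\bar y\in\overline W$ be the center of the valuation ring $R_x\cap\kappa(y)$. It is a specialization of $y$. Choose a basis of the canonical extension at $\bar y$ and lift it to elements $e_a\in\cE_y$. They generate $\cE_y$ by Nakayama's lemma.

Let $Q\subset\Oh_{\XX,y}$ be the preimage of $\Oh_{\overline W,\bar y}\subset\Oh_{W,y}$. By Proposition \ref{prop:huber} the ring $Q$ maps into $\Oh^+_{\Xb,x}$. Let $\Omega_Q\subset\Omega_y$ be the $Q$-module generated by the $\dlog u_i$ and by the $\dlog g$ with $g\in\Oh_{\XX,y}^\times$. It maps into $\Omega^+_x$. These forms generate $\Omega_y$ over $\Oh_{\XX,y}$, and $I_y\subset Q$, so $\Omega_Q$ contains $I\Omega_y$. The logarithmic forms on $\overline W$ at $\bar y$ are generated by logarithmic derivatives of functions invertible at $y$, so they lie in the image of $\Omega_Q$ in $\Omega_y/I\Omega_y$. By the choice of the $e_a$ we now have
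\[
\nabla e_a\in\sum_be_b\otimes\Omega_Q+I\cE_y\otimes\Omega_y=\sum_be_b\otimes\Omega_Q .
\]
Hence $E$ is regular at $x$.

Finally, if $X$ is proper then so is $Y_j$ \cite{Lut}. Given lattices $M_j$, the sheaf $F_j$ is then a logarithmic extension of $M_j/t$ to a proper snc pair. So $M_j/t$ is regular and (b) holds.
\end{proof}

Condition (b) shows that regular connections are stable under subobjects, tensor products and duals. It also shows that regularity can be checked on a Zariski cover of $\XX$.

\subsection{The sheaf of periods}
Put $\cB=\Oh^h\otimes_{\Oh_K}\Kb$. The exponential series converges on $\Oh^h\otimes_{\Oh_K}\Oh_L$ modulo each power of $t$, and so defines a map $\exp$ on this sheaf. In the same way $e^{2\pi\ii\alpha}\in\Oh_\Kb^\times$ is defined for $\alpha\in\Oh_\Kb$, and it equals $1$ exactly when $\alpha\in\ZZ$.

\begin{constr}\label{const:periods}
Let $f$ be a section of $\tau\inv\cM$ over an open set $U\subset\Psi$, and choose a continuous lift of $\arg(f)$ to a real angle. On $U\cap S^\circ$ we can write $f=t^mg$, with $m$ a locally constant integer and $g\in(\Oh^h)^\times$. The angle selects a logarithm $\log g\in\Oh^h$. For $\alpha\in\Oh_\Kb$ we define sections of $\iota_*(\cB|_{S^\circ})$ over $U$ by
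\[
\log f=\log g,\qquad f^\alpha=t^{m\,\eps(\alpha)}\exp(\alpha\log g).
\]
The \textit{sheaf of periods} $\cA\subset\iota_*(\cB|_{S^\circ})$ is the $\tau\inv\cB$-subalgebra generated by all these sections.

With compatible angles, and with the angle $0$ for $t$, we have
\begin{equation}\label{eq:rules}
\begin{gathered}
\log(f_1f_2)=\log f_1+\log f_2,\qquad (f_1f_2)^\alpha=f_1^\alpha f_2^\alpha,\qquad f^{\alpha+\beta}=f^\alpha f^\beta,\\
f^1=f,\qquad \log t=0,\qquad t^\alpha=t^{\eps(\alpha)}.
\end{gathered}
\end{equation}
If $f$ is a unit of $\Oh^h$, then $\log f$ and $f^\alpha$ lie in $\tau\inv\cB$. Increasing the angle by $2\pi$ adds $2\pi\ii$ to $\log f$ and multiplies $f^\alpha$ by $e^{2\pi\ii\alpha}$. Since $dt=0$, we have $d(\log f)=\dlog f$ and $d(f^\alpha)=\alpha f^\alpha\dlog f$. So $d$ maps $\cA$ into $\cA\otimes\Omega$.
\end{constr}

\begin{lemma}\label{lem:stalk}
Let $\psi\in\Psi$, take a chart centered at $y=\tau(\psi)$, and choose angles for $u_1,\dots,u_r$ near $\psi$. Then $\cA_\psi$ is a free $\cB_y$-module with basis
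\[
u^\alpha(\log u)^\nu=\prod_{i=1}^r u_i^{\alpha_i}(\log u_i)^{\nu_i},
\]
where $\nu\in\mathbf N^r$ and $\alpha$ runs over a set of representatives of $(\Oh_\Kb/\ZZ)^r$ containing $0$.
\end{lemma}
\begin{proof}
The group $\cM_y$ is generated by units, $t$ and $u_1,\dots,u_r$. So the listed elements span $\cA_\psi$ by \eqref{eq:rules}.

Suppose that $\sum_\alpha P_\alpha(\log u)u^\alpha=0$ near $\psi$, for finitely many polynomials $P_\alpha$ with coefficients in $R_\Delta\otimes_{\Oh_K}L$ and $\alpha\in\Oh_L^r$. Every neighborhood of $\psi$ meets $\Delta_0^\circ$. There each term is a Laurent series in a uniformizer of $L$, whose coefficients are multivalued holomorphic functions. By analytic continuation the relation holds on the universal cover of $\Delta_0^\circ$. Deck transformations give
\[
\sum_\alpha e^{2\pi\ii\,k\cdot\alpha}\,P_\alpha(\log u+2\pi\ii k)\,u^\alpha=0\qquad\text{for all }k\in\ZZ^r .
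\]
The characters $k\mapsto e^{2\pi\ii k\cdot\alpha}$ of $\ZZ^r$ are distinct. In characteristic zero, the products of distinct characters with monomials in $k$ are linearly independent. Hence each $P_\alpha(\log u+2\pi\ii k)$ vanishes as a polynomial in $k$, and the coefficients of $P_\alpha$ vanish on $\Delta_0^\circ$. By \S\ref{ss:betti} they are zero.
\end{proof}

\begin{prop}\label{prop:poincare}
\begin{enumerate}[(a)]
\item The map $\cB\to R\tau_*\cA$ is an isomorphism.
\item The map $\Kb\to\cA\otimes\Omega^\bullet$ is a quasi-isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
\textit{(a)} The map $\tau$ is proper, and $\cA$ is locally constant on $T=\tau\inv(y)$ by Lemma \ref{lem:stalk}. So the stalk of $R\tau_*\cA$ at $y$ is the Koszul complex of the operators $\gamma_i-1$ on $\bigoplus_\alpha\cB_y[\log u]u^\alpha$. If $\alpha\ne0$, then some $\gamma_i-1$ acts on the $\alpha$-summand as the nonzero scalar $e^{2\pi\ii\alpha_i}-1$ plus a locally nilpotent operator. It is then invertible, and the summand contributes nothing. For $\alpha=0$ we get the Koszul complex of the difference operators on the polynomial ring $\cB_y[\log u]$, which resolves $\cB_y$.

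\textit{(b)} The stalk of $\cA\otimes\Omega^\bullet$ is the Koszul complex of the $\theta_i$ and $\partial_k$. It is a direct sum over $\alpha$. Fix $\alpha$. The corresponding summand is the colimit over $\Delta$ and large $L$ of the Koszul complexes on $(R_\Delta\otimes_{\Oh_K}L)[\log u]u^\alpha$. Termwise integration in $z$ preserves $R_\Delta$. So we may drop the $\partial_k$ and replace $R_\Delta$ by its subring $R'$ of series in $u$ alone.

An element of $R'\otimes\Oh_L$ is a series $\sum_{m\in\ZZ^r}c_mu^{[m]}$ with $c_m\in\Oh_L$, in which the coefficient of each power of $\varpi=t^{1/[L:K]}$ converges on $\Delta$. For $1\le i\le r$ let $Z_i$ be the set of $m$ for which $i$ is the first index with $m_i+\bar\alpha_i\neq0$. The complement $Z_0$ of their union has at most one element. Subseries of convergent series converge, so the complex splits according to the partition $\ZZ^r=Z_0\sqcup\dots\sqcup Z_r$.

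Let $i\ge1$. On $Z_i$ the complex numbers $m_i+\bar\alpha_i$ are bounded away from zero. So $\theta_i+\bar\alpha_i$ is invertible on the corresponding summand of $R'\otimes\Oh_L$. By $\varpi$-adic completeness so is $\theta_i+\alpha_i$. After inverting $t$ and adjoining the logarithms, $\theta_i$ acts on the coefficient of $u^\alpha$ as this operator plus the commuting locally nilpotent operator $\partial/\partial\log u_i$. It is therefore invertible, and this part of the Koszul complex is acyclic.

If $Z_0=\{m\}$, what remains is the Koszul complex on $L[\log u]u^{\alpha+m}$. If $\alpha+m\ne0$, some $\theta_i$ is again a nonzero scalar plus a locally nilpotent operator. Otherwise $\alpha=m=0$, and we have the de Rham complex of a polynomial ring over $L$, which resolves $L$.
\end{proof}

\subsection{The solution functor}
We first show that a connection with a lattice has constant coefficients near each point of $S$. This is a relative version of the normal form of G\'erard and Levelt \cite{GL}.

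\begin{prop}\label{prop:normal}
Let $E$ be a connection on $X_L$ with a lattice $\cE$. Let $\Spf A$ be a chart centered at $y$, and identify sheaves on it with their modules of sections. There is a finite-dimensional $L$-subspace $V\subset E\otimes_AR_\Delta$ such that:
\begin{enumerate}[(a)]
\item $V$ is killed by the $\partial_k$ and stable under the $\theta_i$, and the eigenvalues of the $\theta_i$ on $V$ lie in $\Oh_\Kb$;
\item the map $V\otimes_{\Oh_K}R_\Delta\to E\otimes_AR_\Delta$ is bijective.
\end{enumerate}
\end{prop}
\begin{proof}
We begin over $\widehat R=\CC[[u,z]]$. Let $\widehat\cE=\cE\otimes_A\widehat R$ and let $N\subset\widehat\cE$ be the common kernel of the $\partial_k$. The Taylor projector $\sum_\nu(-z)^\nu\partial^\nu/\nu!$ shows that $N\simeq\widehat\cE/(z)$ and $\widehat\cE=N[[z]]$. So $N$ is a finite $\CC[[u]]$-module without $t$-torsion. The $\theta_i$ act on its finite-dimensional quotients $N/(u)^kN$. Taking the limit of the joint generalized eigenspaces gives
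\[
N=\prod_{\beta\in\CC^r}N_\beta,\qquad u^{[m]}N_\beta\subset N_{\beta+m}.
\]
Each $N_\beta$ is an $\Oh_L$-module. Choose finitely many generators $e_a\in N_{\beta_a}$ of $N$. Since $\CC[[u]]=\prod_m\Oh_Ku^{[m]}$, the module $N_\beta$ is generated over $\Oh_K$ by the elements $u^{[\beta-\beta_a]}e_a$ with $\beta-\beta_a\in\ZZ^r$. So it is finite over $\Oh_K$.

Let $\Sigma$ be a set of representatives for the classes of the $\beta_a$ modulo $\ZZ^r$. Put $N'=\bigoplus_{\beta\in\Sigma}N_\beta$ and $V=N'[1/t]$. Then (a) holds, since the $\theta_i$ preserve $N'$. Every $u^{[m]}$ divides a power of $t$. Therefore the map $N'\otimes_{\Oh_K}\CC[[u]]\to N$ is injective in each weight, and its image contains a power of $t$ times each $e_a$. Hence $V\otimes_{\Oh_K}\widehat R\simeq E\otimes_A\widehat R$.

It remains to prove convergence. We claim that every finite $\Oh_K$-submodule $N'\subset\widehat\cE$ that is killed by the $\partial_k$ and stable under the $\theta_i$ lies in $E\otimes_AR_\Delta$. Fix $j$ and $n$. Regard $F=(\cE/u_j^n)^\an$ as a coherent sheaf on the polydisc $\Delta_j$, which has coordinates $z$ and $u_i$ for $i\neq j$. The operator
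\[
\delta=\sum_{i\ne j}(\theta_i-\theta_j)+\sum_kz_k\partial_k
\]
acts on $F$, and the underlying derivation is the Euler vector field on $\Oh_{\Delta_j}$. The image of $N'$ in the completed stalk $\widehat\cE/u_j^n$ is killed by $t^n$. So it is finite-dimensional over $\CC$, and it is stable under $\delta$. By Lemma \ref{lem:fuchs} it comes from $F(\Delta_j)$. By \eqref{eq:branches}, it follows that $\ell(N')\subset R_\Delta$ for every $A$-linear form $\ell\colon\cE\to A$. As $E$ is projective over $A[1/t]$, this proves the claim.

Thus $V\subset E\otimes_AR_\Delta$. Apply the claim also to the dual $\cE^\vee=\operatorname{Hom}_A(\cE,A)$ and to a suitable multiple of the $\Oh_K$-dual of $N'$. It shows that the basis dual to a $K$-basis of $V$ lies in $E^\vee\otimes_AR_\Delta$. This gives (b).
\end{proof}

Let $\Theta_1,\dots,\Theta_r$ be commuting endomorphisms of a finite-dimensional $\Kb$-vector space, with eigenvalues in $\Oh_\Kb$. On the joint generalized eigenspace with eigenvalue $\alpha$ we put
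\[
u^\Theta=u^\alpha\exp\Bigl(\sum_i(\Theta_i-\alpha_i)\log u_i\Bigr).
\]
The exponential here is a finite sum. So $u^\Theta$ is an invertible matrix over $\cA$, and $\theta_i(u^\Theta)=\Theta_iu^\Theta$.

\begin{constr}\label{const:sol}
For a regular connection $E$ on $X_L$ put $E_\cB=E^h\otimes_L\Kb$ and $E_\cA=\tau\inv E_\cB\otimes_{\tau\inv\cB}\cA$. We define
\[
\Sol(E)=\ker\bigl(\nabla\colon E_\cA\to E_\cA\otimes\Omega\bigr).
\]
This is unchanged when $L$ is enlarged.
\end{constr}

\begin{prop}\label{prop:sol}
The sheaf $\Sol(E)$ is a locally bounded local system, and $\Sol(E)\otimes_\Kb\cA\to E_\cA$ is an isomorphism. The functor $\Sol$ is compatible with tensor products and duals.
\end{prop}
\begin{proof}
By Proposition \ref{prop:criterion} there is a lattice $\cE$. Take $V$ as in Proposition \ref{prop:normal} and put $\Theta_i=\theta_i|_V$. Applying $u^{-\Theta}$ to a basis of $V\otimes_L\Kb$ gives a local basis of $E_\cA$ consisting of horizontal sections. The kernel of $d$ on $\cA$ is $\Kb$ by Proposition \ref{prop:poincare}(b). So $\Sol(E)$ is a local system and $\Sol(E)\otimes\cA=E_\cA$. The compatibility with tensor products and duals follows.

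On $S^\circ$ we have $\cA=\cB$, and $\XX$ is smooth there. Apply \cite[I.2.23]{Del} modulo each $t^n$ and pass to the limit. We find that $\ker(\nabla|\cE^h)$ is a local system of finite free $\Oh_L$-modules on $S^\circ$ which generates $\cE^h$. It spans $\Sol(E)|_{S^\circ}$ and provides the required lattices.
\end{proof}

\subsection{Comparison of cohomology}
\begin{prop}\label{prop:comparison}
For a regular connection $E$ there is a natural isomorphism $H^*_\dR(X_\Kb,E)\simeq H^*(\Psi,\Sol(E))$. The functor $\Sol$ is fully faithful.
\end{prop}
\begin{proof}
Let $E$ be defined over $L$. There are natural maps
\[
R\Gamma(X,E\otimes\Omega^\bullet)\otimes_L\Kb\to R\Gamma(S,E_\cB\otimes\Omega^\bullet)\to R\Gamma(\Psi,E_\cA\otimes\Omega^\bullet)\leftarrow R\Gamma(\Psi,\Sol(E)).
\]
The second is an isomorphism by Proposition \ref{prop:poincare}(a), since $E_\cB$ is locally free over $\cB$. The third is an isomorphism by Propositions \ref{prop:poincare}(b) and \ref{prop:sol}.

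For the first, choose $\cE$ as in Proposition \ref{prop:criterion}(c) and put $\cC=\cE\otimes\Omega^\bullet$. Lemma \ref{lem:torsion}(c) gives
\[
R\Gamma(\XX,\cC)=R\varprojlim_nR\Gamma(Y,\cC/t^n)\simeq R\varprojlim_nR\Gamma(S,(\cC/t^n)^\an)=R\Gamma(S,\cC^h).
\]
Cohomology on the noetherian space $\XX$ commutes with $\otimes_{\Oh_L}\Kb$. So we have to prove that
\begin{equation}\label{eq:invert}
R\Gamma(S,\cC^h)\otimes_{\Oh_L}\Kb\longrightarrow R\Gamma(S,\cC^h\otimes_{\Oh_L}\Kb)
\end{equation}
is an isomorphism. This needs an argument, because $S$ may be non-compact.

Triangulate a compactification of $Y$ so that the boundary and the closures of the strata are subcomplexes. After barycentric subdivision there is a simplicial map $\varphi$ to $[0,1]$ whose zero set is the boundary. Over $(0,1)$ it is a product, compatibly with the strata. The open sets $U_k=\{\varphi>1/k\}$, $k\ge2$, exhaust $S$, and the closure $\overline U_k$ is a compact subset of $U_{k+1}$. By the product structure, restriction from $S$ to $U_k$ preserves the cohomology of every sheaf that is locally constant along the strata. Lemma \ref{lem:constructible} and passage to the limit over $n$ now give $R\Gamma(S,\cC^h)\simeq R\Gamma(U_k,\cC^h)$.

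Cohomology on the compact set $\overline U_k$ commutes with $\otimes_{\Oh_L}\Kb$. Restriction from $U_{k+1}$ to $U_k$ factors through it. So for each $q$ the map of inverse systems
\[
\bigl(H^q(U_k,\cC^h)\otimes_{\Oh_L}\Kb\bigr)_k\longrightarrow\bigl(H^q(U_k,\cC^h\otimes_{\Oh_L}\Kb)\bigr)_k
\]
is a pro-isomorphism. The first system is constant. The Milnor sequence for $S=\bigcup U_k$ therefore shows that \eqref{eq:invert} is an isomorphism.

In degree zero our isomorphism sends a horizontal section to itself. Applied to the regular connection $E_1^\vee\otimes E_2$, it gives $\operatorname{Hom}(E_1,E_2)\simeq\operatorname{Hom}(\Sol E_1,\Sol E_2)$.
\end{proof}

\subsection{Construction of connections}
The next proposition completes the proof of Theorem \ref{thm:main}.

\begin{prop}\label{prop:existence}
Every locally bounded local system $\VV$ is isomorphic to $\Sol(E)$ for a regular connection $E$.
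\end{prop}
\begin{proof}
Cover $\XX$ by finitely many charts. If the assertion holds on each of them, then full faithfulness on the intersections provides gluing data, which are defined over a finite extension of $K$. The glued connection is regular by Proposition \ref{prop:criterion}(b). We may therefore assume that $\XX$ is a chart, with coordinates $u_0,\dots,u_r,z$. We write $Y_j=\{u_j=0\}$, even if this is disconnected.

The fundamental groups involved are finitely generated. So $\VV=\VV_L\otimes_L\Kb$ for some $L$, and $\VV_L|_{Y_j^\circ}=\Lambda_j[1/t]$ for local systems $\Lambda_j$ of finite free $\Oh_L$-modules. Put
\[
\cG=\tau_*(\VV\otimes_\Kb\cA),
\]
with the connection $1\otimes d$. On $S^\circ$ we have $\cG=\VV\otimes\cB$. Let $\cH\subset\cG$ be the subsheaf of sections whose restriction to each $Y_j^\circ(\CC)$ lies in $\Lambda_j\otimes_{\Oh_K}\Oh^h$. We will show that $\cH=\cE^h$ for a lattice $\cE$ in a regular connection.

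\medskip
\noindent\textit{Step 1. The local structure of $\cH$.}
Let $y\in S$, and renumber the coordinates so that exactly $u_0,\dots,u_s$ vanish at $y$. We get a chart centered at $y$ by replacing $u_0$ with $u_0u_{s+1}\cdots u_r$, keeping $u_1,\dots,u_s$, and translating the remaining coordinates. Let $V$ be the space of multivalued sections of $\VV_L$ on $\tau\inv(S_\Delta)$. It has commuting monodromy operators $\gamma_1,\dots,\gamma_s$. Each $\Lambda_j$ with $j\le s$ defines a lattice in $V$ that is stable under the $\gamma_i^{\pm1}$. We denote it by $\Lambda_j$ as well.

The algebra $Q=\Oh_L[\gamma_1^{\pm1},\dots,\gamma_s^{\pm1}]\subset\operatorname{End}(V)$ is finite over $\Oh_L$. So it is a product of complete local $\CC$-algebras $Q_\lambda$ with residue field $\CC$, and all its units are exponentials. Choose $\Theta_i\in Q$ with $\exp(2\pi\ii\Theta_i)=\gamma_i\inv$. The idempotents of $Q$ give decompositions $V=\bigoplus V_\lambda$ and $\Lambda_j=\bigoplus\Lambda_{j,\lambda}$.

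All eigenvalues of $\Theta_i$ on $V_\lambda$ have the same residue. Let $\eps_{i,\lambda}\in\QQ$ be its image under $\eps$, and put $\eps_{0,\lambda}=0$. Modulo $\ZZ$ these numbers depend only on the eigenvalues of the $\gamma_i$, which are constant along strata. So we can enlarge $L$ once, in such a way that $t^{\eps_{i,\lambda}}\in L$ for all $y$, $i$ and $\lambda$.

For $v\in V$ the section $e(v)=u^\Theta v$ of $\VV\otimes\cA$ is single-valued on $\tau\inv(S_\Delta)$. As $u^\Theta$ is invertible, Proposition \ref{prop:poincare}(a) gives
\begin{equation}\label{eq:frame}
\cG|_{S_\Delta}=e(V)\otimes_L\cB,\qquad \nabla e(v)=\sum_{i=1}^se(\Theta_iv)\dlog u_i,\qquad \tau\inv\cG\otimes_{\tau\inv\cB}\cA=\VV\otimes\cA .
\end{equation}
By Construction \ref{const:periods}, over $\Delta_j^\circ$ the operator $u^\Theta$ acts on $V_\lambda$ as $t^{\eps_{j,\lambda}}\exp(\sum_i\Theta_i\log u_i)$. The exponential factor is a unit of $Q\otimes_{\Oh_K}\Oh^h$. Therefore, on $\Delta_j^\circ$,
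\[
\Lambda_j\otimes_{\Oh_K}\Oh^h=e(\Lambda_j')\otimes_{\Oh_K}\Oh^h,\qquad\text{where }\Lambda_j'=\bigoplus_\lambda t^{-\eps_{j,\lambda}}\Lambda_{j,\lambda}.
\]
The lattices $\Lambda_j'$ are stable under the $\Theta_i$.

On a Zariski neighborhood of $y$ in $\XX$, consider the bundle $V\otimes_K\Oh_X$ with the connection $d+\sum\Theta_i\dlog u_i$. Let $\cE_\Theta$ be the saturated lattice defined by the $\Lambda_j'$. A section of $e(V)\otimes_L\cB$ whose restriction to $S^\circ$ is defined over $L$ is itself defined over $L$, since a section of $\Oh^h$ is determined by its restriction to $S^\circ$. So \eqref{eq:saturated} shows that $e$ identifies $\cE_\Theta^h$ with $\cH$ near $y$.

We conclude that each $\cH_n=\cH/t^n$ is an analytic torsion connection, that $\cH=\varprojlim\cH_n$, and that $\cH\otimes_{\Oh_L}\Kb=\cG$. By the definition of $\cH$, a local section of $\cH_n$ is determined by its restriction to $S^\circ$.

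\medskip
\noindent\textit{Step 2. An algebraic sheaf containing $\cH_n$.}
The functions $z$ and $u_i$, $i\ne j$, are \'etale coordinates on $Y_j$. They give an identification $\Oh_\XX/u_j^n=\Oh_{Y_j}[u_j]/u_j^n$, which over $Y_j^\circ$ becomes $\Oh_{\XX_n}=\Oh_{Y_j^\circ}[t]/t^n$. Under it, the restriction of $\cH_n$ to $Y_j^\circ(\CC)$ is the flat bundle attached to the complex local system $\Lambda_j/t^n$. By Theorem \ref{thm:deligne} this is the analytification of a regular connection on $Y_j^\circ$. Let $G_{j,n}$ be its canonical extension to $Y_j$, and put
\[
P_{j,n}=G_{j,n}(*D_j),\qquad P_n=\bigoplus_jP_{j,n}.
\]
By functoriality $\Oh_L$ acts on $P_{j,n}$, and there are reduction maps $P_{j,n+1}\to P_{j,n}$. We let $u_j$ act on $P_{j,n}$ as $t/\prod_{i\ne j}u_i$. Then $P_n$ is a quasi-coherent sheaf on $\XX_n$ with a connection. Its analytification consists of the sections of $\cH_n|_{S^\circ}$ of moderate growth along the $D_j$.

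We claim that $\cH_n\subset P_n^\an$. Use the notation of Step 1, fix $j\le s$, and put $\Theta_i=0$ for $i=0$ and for $i>s$. Choose angles for the global coordinates so that $\sum_{i=0}^r\log u_i=0$. For $v'\in\Lambda_j'$, the restriction of $e(v')$ to $\Delta_j^\circ$ has the form
\[
\exp\Bigl(\sum_{i\ne j}(\Theta_i-\Theta_j)\log u_i\Bigr)v\qquad\text{with }v\in\Lambda_j .
\]
Here the $\log u_i$ are ordinary logarithms of coordinates on $Y_j^\circ$. So this section has moderate growth modulo $t^n$. A section of $\cH$ near $y$ is a combination of sections $e(v')$, for $v'$ in an $\Oh_K$-basis of $\Lambda_j'$. Its coefficients lie in $\Oh^h[1/t]$ and are integral on $\Delta_j^\circ$, so they lie in $\Oh^h[1/\prod_{i\ne j}u_i]$. This proves the claim.

The sheaf $P_n$ is the increasing union of the torsion connections
\[
P_n^{(k)}=\bigoplus_j\ \sum_{a=0}^{n-1}u_j^a\,G_{j,n}(kD_j).
\]
Filter the $j$-th summand by its intersections with the sheaves $t^aP_{j,n}$. The graded pieces are torsion-free logarithmic connections on $Y_j$ with regular generic fiber. So $P_n^{(k)}$ is regular by Lemma \ref{lem:torsion}(a),(b).

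The image of $\cH_n$ in $(P_n/P_n^{(k)})^\an$ is an analytic torsion connection. By Lemma \ref{lem:constructible} its support is a union of strata. These supports decrease with $k$, and their intersection is empty because the stalks of $\cH_n$ are finitely generated. There are only finitely many strata, so $\cH_n\subset(P_n^{(k)})^\an$ for some $k$.

\medskip
\noindent\textit{Step 3. Algebraization.}
By Lemma \ref{lem:torsion}(a),(d), there is a regular torsion connection $F_n\subset P_n$ with $F_n^\an=\cH_n$. Analytification is exact and faithful, so the following statements can be read off from $\cH$: the sheaf $F_n$ is stable under $\Oh_L$; the map $P_{n+1}\to P_n$ induces $F_{n+1}/t^n\simeq F_n$; and the kernel of $t$ on $F_{n+1}$ is $t^nF_{n+1}$. Hence $\cE=\varprojlim F_n$ is a coherent sheaf on $\XX$ without $t$-torsion. It carries a connection and an action of $\Oh_L$, and $\cE^h=\cH$.

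The connection $E=\cE[1/t]$ on $X_L$ is regular by Proposition \ref{prop:criterion}, and $E_\cB=\cG$. By \eqref{eq:frame} we have $E_\cA=\VV\otimes\cA$. Thus $\Sol(E)=\VV$.
\end{proof}

\subsection{Direct images and applications}
The following is the rigid analogue of the regularity theorem for Gauss--Manin connections. On the special fiber we follow the argument of Katz \cite{Kat}.

\begin{thm}\label{thm:gm}
Let $f\colon X'\to X$ be a smooth proper morphism and let $E\in\MIC^\reg(X'_\Kb)$. Then the Gauss--Manin connection on $R^qf_*(E\otimes\Omega^\bullet_{X'/X})$ is regular for every $q$.
\end{thm}
\begin{proof}
We check Proposition \ref{prop:criterion}(b). For this we may replace $\XX$ by a smooth affine neighborhood of one $\eta_j$, and then extend $K$. So we can assume that $E$ is defined over $K$ and that $f$ extends to a strictly semistable model $\XX'$ of $X'$. The map $\XX'\to\XX$ is proper \cite{Lut}. After shrinking $\XX$, the closures of all strata of $\XX'$ are smooth over $Y$. Then $f^*\Omega_\XX\to\Omega_{\XX'}$ is a locally split injection. Let $\Omega_f$ be its cokernel.

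For a coherent sheaf $F$ with logarithmic connection on $\XX'$, put $H^q(F)=R^qf_*(F\otimes\Omega_f^\bullet)$. This sheaf is coherent and has a Gauss--Manin connection \cite{KO}, compatible with long exact sequences. Choose a lattice $\cE$ of $E$ as in Proposition \ref{prop:criterion}(c). The quotient of $H^q(\cE)$ by its $t$-torsion is a lattice of the connection in the statement. Its reduction is a quotient of $H^q(\cE)/t\subset H^q(\cE/t)$. By d\'evissage it is enough to show that $H^q(F)$ is regular on $Y$ whenever $F$ is a regular logarithmic connection on one component $(Z,D)$ of the special fiber of $\XX'$.

Extend $Z\to Y$ to a morphism $\overline Z\to\overline Y$, where $\overline Y$ is an snc compactification of $Y$ and $(\overline Z,\overline D)$ is as in Theorem \ref{thm:achinger}(c). Then $F$ extends to a coherent logarithmic connection $\overline F$. The preimage of $Y$ is $Z$, because $Z\to Y$ is proper. By generic smoothness applied to the strata of $\overline D$, the morphism is log smooth over an open subset of $\overline Y$ containing $Y$ and the generic points of the boundary. Over this subset, the relative logarithmic de Rham cohomology of $\overline F$ is a coherent logarithmic connection extending $H^q(F)$. So $H^q(F)$ is regular.
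\end{proof}

\begin{cor}\label{cor:apps}
Assume that $X$ is geometrically connected, and let $E\in\MIC^\reg(X_\Kb)$.
\begin{enumerate}[(a)]
\item The space $H^*_\dR(X_\Kb,E)$ is finite-dimensional. Its Euler characteristic is $\operatorname{rk}(E)\sum_j\chi(Y_j^\circ(\CC))$.
\item The Tannakian group of $E$ in $\MIC(X_\Kb)$ is the Zariski closure of the monodromy group of $\Sol(E)$.
\item Suppose that every finite \'etale cover of every $X_L$ splits after a finite extension of $L$. Then $E$ is trivial.
\end{enumerate}
\end{cor}
\begin{proof}
\textit{(a)} The space $\Psi$ has the homotopy type of a finite complex. The torus bundles over the strata outside $S^\circ$ do not contribute to $\chi(\Psi)$.

\textit{(b)} The space $\Psi$ is connected, by Theorem \ref{thm:main} in degree zero. Regular connections are stable under subquotients, tensor products and duals among all connections. The same holds for locally bounded local systems among all local systems. So $\Sol$ identifies the Tannakian categories generated by $E$ and by $\Sol(E)$.

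\textit{(c)} The monodromy group of $\Sol(E)$ is finitely generated and linear. If it is nontrivial, it has a nontrivial finite quotient by Malcev's theorem. This gives a connected finite cover of $\Psi$ of degree greater than one. The direct image of $\Kb$ from this cover is a locally bounded local system. It is a commutative algebra with nondegenerate trace form, whose global sections are $\Kb$. By Theorem \ref{thm:main} it comes from a finite \'etale algebra on some $X_L$. Idempotents of this algebra are horizontal, so it has no nontrivial idempotents over any extension of $L$. This contradicts the assumption.
\end{proof}

\subsection{Closing remarks}
We comment on the hypotheses and on what is not proved here.
\begin{enumerate}
\item The points of $\Xb\setminus X$ are needed. On the closed unit disc, the connection $d+dz$ is regular at every point of $X$. It is nontrivial, because $e^{-z}$ does not converge there. But for the standard model $\Psi=\CC$ is contractible.

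\item Let $X=\mathbf G_m/q^\ZZ$ with $q=t^3$, so that $\Psi$ is a two-dimensional torus. Let $E_{\alpha,c}$ be the sheaf of functions with $g(qu)=cg(u)$, with the connection $d+\alpha\dlog u$. It is regular exactly when $|\alpha|\le1$. Its solution $u^{-\alpha}$ has the monodromies $e^{-2\pi\ii\alpha}$ and $c\inv q^{-\eps(\alpha)}$. So in rank one Theorem \ref{thm:main} is the isomorphism
\[
(\Oh_\Kb\times\Kb^\times)/\ZZ\cdot(-1,q)\ \simeq\ \Oh_\Kb^\times\times\Kb^\times .
\]
With $K$ in place of $\Kb$, the two sides have torsion subgroups $\ZZ/3\times\QQ/\ZZ$ and $(\QQ/\ZZ)^2$. So there is no such tensor equivalence over $K$ itself.

\item The example also shows that $\Sol$ depends on $\eps$. By Construction \ref{const:periods}, $\Sol(E)$ does not depend on $\eps$ when the eigenvalues in Proposition \ref{prop:normal} have rational residues.

\item We have not treated irregular connections, or spaces that are not defined over a discretely valued field. The method uses complex analysis on the special fiber. It therefore says nothing in positive residue characteristic, and in particular nothing about the finite generation problem for proper spaces raised in \cite{AHLS}.
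\end{enumerate}

\subsection{Relation to logarithmic Riemann--Hilbert correspondences}\label{ss:relation-log}
Kato--Nakayama \cite{KN}, Illusie--Kato--Nakayama \cite{IKN} and Ogus \cite{Ogu} describe logarithmic connections on complex analytic log spaces in topological terms, and Achinger \cite{Ach} supplies the algebraic theory. Our sheaf $\cA$ is modeled on their sheaves of logarithms and complex powers. It differs from them in two ways: the exponents vary in $\Oh_\Kb$, and $\log t$ and $t^\alpha$ are specialized to constants. The second feature is analogous to the choice of a branch of the logarithm in Coleman integration.

In \cite{Ach} Achinger announces further work on rigid spaces over $\CC((t))$. To our knowledge, the version that he has presented in lectures concerns $\CC$-linear connections, which include a derivative with respect to $t$. It relates them to complex local systems on the total space of the Betti realization over the circle. We neither use nor reprove that statement. A connection relative to $K$ admits a compatible derivative with respect to $t$ only in special cases. For $E_{\alpha,c}$ above, integrability would force $\alpha\in\CC$. Theorem \ref{thm:main} classifies all regular relative connections, and this is why non-archimedean coefficients and local boundedness appear.

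\subsection{Relation to other comparison theorems}\label{ss:relation-other}
When the model $\XX$ is smooth, we have $\Psi=S$ and $\cA=\cB$, and a locally bounded local system has a global lattice. Theorem \ref{thm:main} is then essentially Deligne's theorem with parameters. Such a theory was developed by Hai and dos Santos \cite{HdS} for smooth schemes over a complete local $\CC$-algebra with a given relative compactification. For the trivial connection and arbitrary reduction, comparisons between de Rham cohomology and the cohomology of the nearby fiber were studied by Stewart--Vologodsky \cite{SV}, Berkovich \cite{Ber} and Achinger--Talpo \cite{AT}. Definition \ref{def:regular} is the differential counterpart of tameness relative to $K$ in \cite{AHLS}, which is also tested on $\Xb$.

\appendix

\section{Convergence of formal solutions}

We prove the version of Fuchs's convergence theorem that was used in Proposition \ref{prop:normal}. We need it for sheaves that are not locally free, and without shrinking the polydisc.

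\begin{lemma}\label{lem:fuchs}
Let $\Delta$ be an open polydisc centered at $0$, with Euler vector field $\mathrm{Eu}$. Let $F$ be a coherent sheaf on $\Delta$ generated by finitely many global sections. Let $\delta\colon F\to F$ be a $\CC$-linear map with $\delta(gs)=\mathrm{Eu}(g)s+g\delta(s)$. Then every finite-dimensional $\delta$-stable subspace of the completed stalk $\widehat F_0$ lies in the image of $F(\Delta)$.
\end{lemma}
\begin{proof}
Choose a surjection $\Oh^N\to F$. Since $\Delta$ is Stein, $\delta$ lifts to an operator $\mathrm{Eu}+B$ on $\Oh^N$, where $B$ is a holomorphic matrix on $\Delta$. Both operators preserve the adic filtrations at $0$. So $\widehat\Oh_0^N$ and $\widehat F_0$ are the products of their topological generalized eigenspaces, and the surjection is onto in each factor. On the graded piece of degree $k$, the eigenvalues of $\mathrm{Eu}+B$ are those of $B(0)$ shifted by $k$. Hence every generalized eigenspace in $\widehat\Oh_0^N$ is finite-dimensional. It is enough to show that its elements converge on $\Delta$.

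Arrange a basis of such a space into one column vector $w$ of formal series. Then $(\mathrm{Eu}+B')w=0$ for a holomorphic matrix $B'$ on $\Delta$. In terms of homogeneous components,
\[
(k+B_0')\,w_k=-\sum_{l=1}^kB_l'\,w_{k-l}.
\]
Take supremum norms on a closed polydisc $\Delta'\subset\Delta$ centered at $0$. The norms $\|B_l'\|$ are bounded by a constant $C$. So $\|w_k\|\le\frac{2C}{k}\sum_{l<k}\|w_l\|$ for large $k$, and $\|w_k\|$ grows at most polynomially. Thus $\sum w_k$ converges locally uniformly on the interior of $\Delta'$. As $\Delta'$ was arbitrary, it converges on $\Delta$.
\end{proof}

\end{document}
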